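# Arthur's multiplicity formula for GSp(2n) and GSO(2n), and multiplicity one for real Arthur packets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decompose the whole discrete automorphic spectrum of the quasisplit symplectic and even orthogonal similitude groups over a number field into global Arthur packets. In general rank this was known only for generic parameters. We also prove that the Arthur packets of the real quasisplit groups Sp(2n) and SO(2n) are multiplicity free.

## 1. Results

Let $G$ be $\mathrm{Sp}(2n)$ or a quasisplit $\mathrm{SO}(2n)$. Let $\tilde G=(\mathbb G_m\times G)/\mu_2$ be its similitude group, $\lambda$ the similitude character, and $Z=\mathbb G_m$ the scalars. As in [A] and [X3], in the orthogonal case representations are taken modulo the outer automorphism $\theta$ at each place, and test functions are $\theta$-invariant.

Over a number field $F$, Arthur [A] proved
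$$L^2_{\rm disc}(G)=\bigoplus_\psi L^2_\psi(G),\qquad L^2_\psi(G)=m_\psi\bigoplus_{\pi\in\Pi_\psi,\ \langle\cdot,\pi\rangle=\varepsilon_\psi}\pi .$$
Here $m_\psi\in\{1,2\}$ and $\varepsilon_\psi$ is a character of the component group $\mathcal S_\psi$. Induction from $\tilde G(F)Z(\mathbb A)G(\mathbb A)$ decomposes $L^2_{\rm disc}(\tilde G,\tilde\zeta)$ into pieces $L^2_\psi(\tilde G,\tilde\zeta)$ [X1, Lemma 5.3]. The problem is to determine which lifts of each $\pi$ occur.

Let $Y$ be the group of characters of $\tilde G(\mathbb A)/\tilde G(F)Z(\mathbb A)G(\mathbb A)$. If $s\in\mathcal S_\psi$ cuts out an even-dimensional summand $\psi'$, put $\alpha(s)=\det\psi'\circ\lambda\in Y$. Put $\mathcal S_{\tilde\psi}=\ker\alpha$. For $\tilde\pi$ lying over $\pi$, let $\langle\cdot,\tilde\pi\rangle$ be the restriction of $\langle\cdot,\pi\rangle$ to $\mathcal S_{\tilde\psi}$. The same definitions apply locally.

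**Theorem A.** *Let $\psi$ be any discrete global parameter of $G$. Let $\tilde\zeta$ be a character of $Z(F)\backslash Z(\mathbb A)$ that agrees on $\mu_2(\mathbb A)$ with the central character of $\Pi_\psi$. There is a global packet $\Pi_{\tilde\psi}=\otimes'_v\Pi_{\tilde\psi_v}$, canonical up to twisting by $Y$, such that*
$$L^2_\psi(\tilde G,\tilde\zeta)=m_\psi\bigoplus_{\omega\in Y/\alpha(\mathcal S_\psi)}\ \bigoplus_{\substack{\tilde\pi\in\Pi_{\tilde\psi}\\ \langle\cdot,\tilde\pi\rangle=\varepsilon_\psi|\mathcal S_{\tilde\psi}}}\tilde\pi\otimes\omega .$$

This is Arthur's conjecture for $\tilde G$, as formulated in [X3, Conjecture 1.1]. The proof requires two local theorems.

**Theorem B.** *Over every local field of characteristic zero, the Arthur packets of $G$ are multiplicity free.*

**Theorem C.** *Over every such field, each lift $\tilde\psi$ of an Arthur parameter $\psi$ has a packet $\Pi_{\tilde\psi}$. It consists of one lift of each $\tilde G$-orbit in $\Pi_\psi$, has a single central character, and contains the L-packet of $\phi_{\tilde\psi}$. These packets are stable and satisfy the ordinary endoscopic character identities.*

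**Previous results.**

- Xu proved Theorem A for generic $\psi$ [X1, X2]. For $\mathrm{GSp}(4)$ it was announced by Arthur and proved by Gee–Taïbi [GT]. The nongeneric case in general rank is new.
- Theorem B is due to Mœglin over $p$-adic fields [M2] and to Mœglin–Renard over $\mathbb C$ [MR1]. Over $\mathbb R$ it is a stated goal of [MR2]. It was known for unipotent parameters [M4] and under regularity hypotheses [AMR, MR2]. To my knowledge the general real case is new. Our proof is uniform in the field.
- Over $p$-adic fields, Theorem C is contained in the main results of [X3], which we use. Over $\mathbb R$ we prove it directly, rather than by comparison with the packets of Adams–Barbasch–Vogan.

Like [X1–X3], we use Arthur's classification [A, AG+] and the stabilized twisted trace formula [MW]. These rest on the twisted weighted fundamental lemma, proved in the recent preprint [HD]. We do not prove that the *global* packets are compatible with endoscopic transfer. Even for generic parameters, [X2] proves this only in part, and Theorem A does not need it.

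**Method.** Stability alone does not determine the lifts, because a packet can support several independent stable distributions. In §3 we split local packets into two parts, each described by a simpler packet. This proves Theorem B and a rigidity statement (§4). The trace formula on the fibres of $\lambda$, applied to $\psi$ plus auxiliary parameters, supplies the hypotheses of that statement (§§5–7). One scalar then remains for each fibre, and in §8 we show that these scalars form a character.

Several ideas have precedents. Lemma 3.1 is a form of the Jantzen–Mínguez derivative. Lemma 3.3 is related to the $p$-adic packet deformations of Xu and Atobe [At]. The operator calculation in Proposition 3.4 is in the spirit of [AG+]. Auxiliary co-tempered places appear in [A, Ch. 7].

## 2. Local preliminaries

Let $K$ be a local field of characteristic zero, with Langlands group $L_K$. We use the same letter for a parameter of $\mathrm{GL}_N$ and its representation, and write $\rho_t=\rho|\cdot|^t$. For irreducible $\delta$, write $\delta\nu_b=\delta\otimes\nu_b$, where $\nu_b$ is the $b$-dimensional representation of Arthur's $\mathrm{SL}_2$. We call $b$ the *level*, and set $\nu_0=0$.

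A parameter $\psi$ of $G$ is an orthogonal sum of such representations, with trivial determinant if its dimension is odd. We allow the possibly unbounded local components of global parameters. Write $\psi=\psi^{\rm gp}+\zeta+\zeta^\vee$, where $\psi^{\rm gp}$ is the sum of the orthogonal irreducible constituents.

Call a parameter *neutral* if it has even dimension and trivial determinant, so that its group is split orthogonal. A neutral $\beta\subset\psi$ defines $s_\beta\in\mathcal S_\psi$, acting by $-1$ on $\beta$. Arthur's element $s^\circ_\psi$, the image of $-1\in\mathrm{SL}_2$, has this form. Put
$$\Theta_\psi=\sum_{\pi\in\Pi_\psi}\langle s_\psi^\circ,\pi\rangle\,\pi .$$
For a sum $T$ over a packet, $T[s]$ denotes the sum with each term multiplied by $\langle s,\pi\rangle$. If $x,y$ are stable and one of them lives on a split orthogonal group, $x\star y=y\star x$ denotes the endoscopic transfer of $x\otimes y$.

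We use the following known facts.

**(L1)** [A, §2.2, Prop. 2.4.3]. The distribution $\Theta_\psi$ is stable, and is characterized by transferring to the twisted character of $\psi$ on $\mathrm{GL}_N$. One has $\Theta_\psi\star\Theta_\beta=\Theta_{\psi+\beta}[s_\beta]$. Transfer commutes with parabolic induction. For bounded $\rho$, the multiset $\Pi_{\psi+\rho+\rho^\vee}$ consists of the constituents of the $\rho\rtimes\pi$ with $\pi\in\Pi_\psi$, compatibly with the pairings.

**(L2)** The *height* of an irreducible representation is the sum of the squares of the real exponents of its L-parameter. By the Langlands classification, the other constituents of its standard module have smaller height and no larger maximal exponent. The packet $\Pi_\psi$ contains $\Pi_{\phi_\psi}$, compatibly with the pairings [A, Prop. 7.4.1]. Its other members have smaller height and no larger maximal exponent ([A, §2.2]; cf. [X3, Lemma 9.2]). The member of $\Pi_{\phi_\psi}$ with trivial character is called the *top member*.

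**(L3)** For $\pi\in\Pi_{\psi^{\rm gp}}$, the representation $\zeta\rtimes\pi$ is irreducible [M1, M3, MR1, MR3].

For the unbounded part of $\zeta$ at an archimedean place, replace summands by their duals so that no two coordinates of its infinitesimal character have integral sum. These coordinates have real part outside $\frac12\mathbb Z$. No root of the unipotent radical is then integral, and irreducibility follows (see [R]).

**(L4)** Let $\psi$ be bounded and $\pi\in\Pi_\psi$. The Plancherel measure of $\delta_t\otimes\pi$ is independent of $\pi$ [A, Prop. 2.3.1]. Let $\beta$ be neutral, with all its constituents occurring in $\psi^{\rm gp}$. Then the standard operator
$$M_\beta(t):\beta_t\rtimes\pi\to\beta_{-t}\rtimes\pi$$
has leading term $c\,t^e\langle s_\beta,\pi\rangle$ at $t=0$, where $c\ne0$ and $e$ are independent of $\pi$. Here $s_\beta$ depends only on the multiplicities in $\beta$ modulo 2.

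This is the local intertwining relation [A, Thm. 2.4.1] for an element with trivial image in the component group. It needs no multiplicity hypothesis, since a unitary matrix whose trace equals its size is the identity. In particular, $\langle s_\beta,\pi\rangle$ depends only on the representation $\pi$. So *no cancellation occurs in $\Theta_\psi[s_\beta]$*.

**(L5)** Let $\mathbf v$ be the standard representation of the Deligne $\mathrm{SL}_2$ if $K$ is $p$-adic. If $K$ is archimedean, let $\mathbf v$ be the restriction of $\mathrm{Ind}_{\mathbb C^\times}^{W_{\mathbb R}}(z/|z|)$ to $L_K$. For $b\ge2$ put
$$X=(\delta\nu_{b-1})_{1/2},\qquad U=U(\delta,b)=\delta\nu_b+\delta\nu_{b-2},\qquad U'=\delta\otimes\mathbf v\otimes\nu_{b-1}.$$
For self-dual $\delta$, the composition series at the end of the complementary series is [T, BR]
$$X\times X^\vee=U+U'. \tag{2.1}$$
Here $U$ and $U'$ denote irreducible unitary representations of the general linear group.

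## 3. The structure of local packets

Fix a bounded irreducible $\delta$ and $x>0$. Consider the Grothendieck group of representations with all exponents at most $x$, summed over a Witt tower or over all $\mathrm{GL}_N$. Let $\xi$ denote induction with $\delta_x$. This group is a free $\mathbb Z[\xi]$-module on the standard modules not involving $\delta_x$. "Degree" means degree in $\xi$.

**Lemma 3.1.** *Suppose $\delta_x$ occurs exactly $k$ times in the Langlands datum of $\pi$. Let $\pi^\flat$ be obtained by deleting these factors. Then $\pi^\flat$ has degree $0$, and $\pi=\xi^k\pi^\flat+{}$terms of lower degree.*

*Proof.* Let $D_j\pi$ be the coefficient of $(\delta_x^{\times j})^\vee$ in the semisimplified Jacquet module. In the orthogonal case use the $\theta$-symmetrized Jacquet module. For $\mathrm{GL}_N$, use the opposite parabolic and omit the dual.

Over archimedean fields the Jacquet module is $H_0(\mathfrak n,\cdot)$. The exponent in question is the most extreme one allowed, so it does not occur in higher homology [HS, Prop. 2.32]. Thus over every field $D_j$ is additive and takes representations to representations. It is read off from the term of maximal growth of the character as the general linear block goes to infinity (Casselman; [HS, Thm. 3.6]).

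Apply the induced character formula to a standard module. Normalized tempered characters are bounded, and discrete series characters decay when their eigenvalues separate. So maximal growth occurs only when the block is filled by whole discrete series factors of exponent $x$. Therefore $D_j=\frac1{j!}(\partial/\partial\xi)^j$.

Since $\pi$ is a quotient of a standard module of degree $k$, positivity gives $D_j\pi=0$ for $j>k$. Likewise $\deg\pi^\flat=0$. Finally, $\pi$ embeds in $(\delta_x^{\times k})^\vee\rtimes\pi^\flat$. Frobenius reciprocity gives $0\ne D_k\pi\le\pi^\flat$. ∎

For the rest of this section, $\sigma=\delta\nu_b$ is orthogonal, $b\ge2$, $x=(b-1)/2$, and $\sigma'=\delta\nu_{b-2}$. Then $U=\sigma+\sigma'$ and $U'$ are neutral. All parameters are bounded, with levels at most $b$. Let $m=m(\psi)$ be the multiplicity of $\sigma$ in $\psi$. Let $\psi^\flat$ be obtained by replacing every $\sigma$ by $\sigma'$.

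**Lemma 3.2.** *The members of $\Pi_\psi$ have degree at most $m$. The map $\pi\mapsto\pi^\flat$ is a bijection of multisets from the members of degree $m$ onto $\Pi_{\psi^\flat}$. It satisfies $\langle s_\beta,\pi\rangle=\langle s_{\beta^\flat},\pi^\flat\rangle$.*

*Proof.* Apply Lemma 3.1 and its dual to $\delta_x^{\times m}\times\psi^\flat\times\delta_{-x}^{\times m}$. The constituent $\psi$ occurs once, and every other self-dual constituent has degree less than $m$. Expanding in twisted standard characters gives
$$\Theta_\psi=\xi^m\Theta_{\psi^\flat}+\text{terms of lower degree}.$$
The sign is fixed by the top member. By transfer, the same formula holds for $\Theta_\psi[s_\beta]$. There is no cancellation in these sums, so Lemma 3.1 gives the result. ∎

If $U\subset\psi$, put $\Pi^\pm_\psi=\{\pi\in\Pi_\psi:\langle s_U,\pi\rangle=\pm1\}$.

**Lemma 3.3.** *There are signs $g(\psi)$, with $g(\psi+U)=-g(\psi)$, such that as multisets*
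$$\Pi^-_{\psi+U}=\{\pi\in\Pi_{\psi+U'}:\langle s_{U'},\pi\rangle=g(\psi)\}.$$

*Proof.* By (2.1), $X\times\psi\times X^\vee$ has two constituents, with parameters $\psi+U$ and $\psi+U'$. Taking twisted characters gives
$$X\rtimes\Theta_\psi=\Theta_{\psi+U}+\gamma(\psi)\Theta_{\psi+U'},\qquad\gamma(\psi)=\pm1. \tag{3.1}$$
The first sign is fixed by the top member. We also have $X\rtimes\Theta_\psi=\Theta_\psi\star(X\rtimes1)$. Applying (3.1) to the zero parameter yields
$$\Theta_{\psi+U}-\Theta_{\psi+U}[s_U]=\gamma(0)\Theta_{\psi+U'}[s_{U'}]-\gamma(\psi)\Theta_{\psi+U'}.$$
This proves the equality of multisets, with $g(\psi)=-\gamma(0)\gamma(\psi)$.

By (2.1), $X\times X\rtimes\Theta_\psi=\Theta_{\psi+2U}+\Theta_{\psi+2U'}$. Compute the left side instead by applying (3.1) twice. The term $\Theta_{\psi+U+U'}$ appears with coefficient $\gamma(\psi)+\gamma(\psi+U)$, which must therefore vanish. ∎

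**Proposition 3.4.** *If $U\subset\psi$, every member of $\Pi_\psi^+$ has degree $m$, and every member of $\Pi^-_\psi$ has degree $m-1$.*

*Proof.* Let $\pi\in\Pi_\psi$ have degree $k$. We first prove
$$\langle s_U,\pi\rangle=(-1)^{m-k}. \tag{3.2}$$
Put $W=\sigma'\times\sigma'$. Then $U$ is the socle of $\delta_{-x}\times W\times\delta_x$, so
$$U_t\rtimes\pi\subset I_t:=\delta_{t-x}\times W_t\times\delta_{t+x}\rtimes\pi.$$
Consider the standard operator
$$J(t):I_t\to\delta_{t-x}\times\delta_{-t-x}\times W_t\rtimes\pi .$$
If $G$ is orthogonal and $\dim\delta$ is odd, we read these operators on the full orthogonal group.

We claim that $J_0=\lim_{t\to0}t^kJ(t)$ exists and is nonzero on $U\rtimes\pi$. Write $W$ and $\pi$ as quotients of standard modules. On these, $J(t)$ is a product of rank-one operators. All lie in the closed positive chamber, because no exponent exceeds $x$.

Exactly $k$ of them have a pole at $0$: those exchanging $\delta_{t+x}$ with a factor $\delta_x$. These poles are simple, with scalar residue. At $t=0$, each other factor is either an isomorphism or is induced from the Langlands operator of a standard module.

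Hence $J_0$ exists, and its cokernel has no constituent of the maximal height occurring in its target. So its image has such a constituent. But $I_0/(U\rtimes\pi)$ has none. This proves the claim.

Factor $M_U(t)=J'(t)M_W(t)Q(t)J(t)$. Here $Q(t)$ exchanges $\delta_{t-x}$ and $\delta_{-t-x}$, and $J'(t)$ is the standard operator in the direction opposite to $J(-t)$. Thus, on $U_t\rtimes\pi$,
$$J(-t)M_U(t)=j(t)M_W(t)Q(t)J(t),$$
where $j(t)$ is a product of inverse Plancherel measures. The leading term of $Q$ is scalar. By (L4), the leading terms of $j$ and $M_W$ are scalars independent of $\pi$. Comparing leading terms shows that $(-1)^k\langle s_U,\pi\rangle$ is independent of $\pi$. The top member then gives (3.2).

This settles the case $m=1$. For $m\ge2$, $\pi$ is a summand of $\sigma\rtimes\pi_1$ for some $\pi_1\in\Pi_{\psi-2\sigma}$, say of degree $k_1$.

The representation $\sigma\times\delta_{-x}$ is irreducible. To see this, start with the irreducible unitary representation $\delta\nu_{2b-1}\times\delta$. Delete the exponents $b-1,\dots,1$ using Lemma 3.1, then twist and dualize. Consequently
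$$\pi\hookrightarrow\sigma\times\delta_{-x}^{\times k_1}\rtimes\pi_1^\flat\hookrightarrow\delta_{-x}^{\times(k_1+1)}\times X\rtimes\pi_1^\flat,$$
so $k\ge k_1+1$. Together with (3.2), this settles $m=2$. For $m\ge3$ we have $\langle s_U,\pi_1\rangle=\langle s_U,\pi\rangle$. Then (3.2) gives $k\ge k_1+2$, and induction on $m$ finishes the proof. ∎

**Proof of Theorem B.** Induct on the largest level $b$, and then on the number of constituents of that level. By (L3), we may assume $\psi=\psi^{\rm gp}$. If $b=1$, the packet is a tempered L-packet.

Otherwise choose $\sigma\subset\psi$ of level $b$. By (L1), it suffices to treat $\psi+2\sigma'$, so we may assume $U\subset\psi$. Then $\Pi_\psi^+$ is in bijection with $\Pi_{\psi^\flat}$, and $\Pi^-_\psi\subset\Pi_{\psi-U+U'}$. Both are multiplicity free by induction. They are disjoint because their members have different degrees. ∎

## 4. Rigidity on a fibre of the similitude character

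We need two facts about $\tilde G(K)$.

**(S1)** There is a local Langlands correspondence compatible with induction and endoscopic transfer. See [X2, Thm. 8.12] and [X3, §§5, 9]; the archimedean case is due to Langlands and Shelstad. The stable standard characters $[\tilde\phi]$ form a basis of the stable virtual characters.

We define $\star$ using the natural maps $\mathrm{GSpin}(N_1)\times\mathrm{GSpin}(N_2)\to\mathrm{GSpin}(N_1+N_2)$, with one factor neutral. This covers all ordinary elliptic endoscopic data of $\tilde G$. Central characters multiply under these maps.

**(S2)** The characters of $\tilde G(K)/G(K)$ that fix $\tilde\pi$ are generated by the $\det\sigma\circ\lambda$, for $\sigma$ an orthogonal constituent of its L-parameter. If $\tilde\pi$ lies over $\Pi_\psi$, they include $\det\sigma\circ\lambda$ for every orthogonal $\sigma\subset\psi$. See [X2, §2.1] and [X3, Lemma 6.3]. The latter is deduced from Arthur's character identities, and the same proof applies over $\mathbb R$.

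Fix $a\in K^\times$, and restrict all characters to $G^a(K)$, where $G^a=\lambda^{-1}(a)$. Twisting now multiplies a character by a scalar.

Call a parameter *compatible* with $a$ if $\det\sigma(a)=1$ for all its orthogonal constituents $\sigma$. Call $\tilde\pi$ *visible* if its restricted character is nonzero. By (S2), this happens exactly when its L-parameter is compatible. Visible representations, one from each twist class, have linearly independent restricted characters. Let $\mathcal V(\psi)$ be the span of those lying over $\Pi_\psi$. It is zero unless $\psi$ is compatible.

Define a linear map $p$ on standard modules. It sends the module with enhanced parameter $(\tilde\phi,\tilde\epsilon)$ to $[\tilde\phi]$ if $\tilde\epsilon=1$, and to zero otherwise. It is a projection onto the stable characters and commutes with induction.

Put $xy=p(x\star y)$, so that $[\tilde\phi_1][\tilde\phi_2]=[\tilde\phi_1\tilde\phi_2]$. The stable characters on the split orthogonal groups form a commutative ring $\mathcal R$. Those on any of our Witt towers form an $\mathcal R$-module. Order the monoid of L-parameters and take leading terms. This shows that $\mathcal R$ is a domain and that these modules are torsion free. The same holds for tensor products over several places.

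Put $r_\rho=|\omega_\rho(a)|^{-1/2}\rho\rtimes1$, where $\omega_\rho$ is the central character. We also write $r_\rho$ for the corresponding induction operator. It is injective if $\rho+\rho^\vee$ is compatible, as one sees on the standard modules of greatest height. By (L3), $\mathcal V(\psi)=r_\zeta\mathcal V(\psi^{\rm gp})$. Lemma 3.1 passes to $\tilde G$ by restriction to $G$, and we now take $\xi=r_{\delta_x}$.

The *top coefficient* of a stable character, relative to $\psi$, is its coefficient at $\phi_\psi$.

Extend scalars to any field $\Omega\supset\mathbb C$. A *test family* is a finite family $(\beta_i,\Phi_i)$ with the following properties:

- $(\beta_0,\Phi_0)=(0,1)$, and each $\beta_i$ is neutral and compatible;
- each $\Phi_i$ is stable, with nonzero top coefficient relative to $\beta_i$;
- $\Phi_i\star\Phi_j\in\mathcal V(\beta_i+\beta_j)$ for $i\ne j$.

The family is *rich for $\psi$* if, for every orthogonal constituent $\delta\nu_c$ of $\psi+\sum\beta_i$ with $c\ge2$, at least three indices satisfy $\beta_i^{\rm gp}=U(\delta,c)$.

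**Proposition 4.1.** *Let $\psi$ be compatible, and let $(\beta_i,\Phi_i)$ be a test family rich for $\psi$.*

1. *If $\beta_i^{\rm gp}=U(\delta,c)$, the line $\Omega\Phi_i$ depends only on $\beta_i$.*
2. *Let $E_i$ be stable, with $E_0\in\mathcal V(\psi)$ and*
$$E_i\star\Phi_j+E_j\star\Phi_i\in\mathcal V(\psi+\beta_i+\beta_j)\qquad(i\ne j). \tag{4.1}$$
*If each $E_i$ has top coefficient zero relative to $\psi+\beta_i$, then every $E_i$ vanishes.*

*Proof.* Write $\beta_i=\beta_i^{\rm gp}+\zeta_i+\zeta_i^\vee$. The conditions with $j=0$ show that $\Phi_i$ is divisible by $r_{\zeta_i}$ and $E_i$ by $r_\zeta r_{\zeta_i}$. The quotients are stable, because these operators are injective and commute with $p$. So we may assume that all parameters have good parity.

Induct on the number of distinct constituents of level at least 2 in $\psi+\sum\beta_i$. If there are none, all the packets are tempered. A stable sum over such a packet is determined by its top coefficient. Hence $E_0=0$, and then every $E_i=0$.

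Otherwise choose $\sigma=\delta\nu_b$ of maximal level, and use the notation of §3. Put $m_i=m(\beta_i)$. The conditions with $j=0$ give $\deg\Phi_i\le m_i$ and $\deg E_i\le m+m_i$. Let $\Phi_i^\flat$ and $E_i^\flat$ be the coefficients in these degrees. By Lemma 3.2, they satisfy the hypotheses for $\psi^\flat$ and the $\beta_i^\flat$. Induction gives (1) for $(\delta,c)$ other than the chosen pair, and gives
$$\deg E_i<m+m_i .$$

Suppose $\beta_i=U$. Choose $c_i\ne0$ so that $\Phi_i^\flat-c_ir_{\sigma'}$ has top coefficient zero. Apply (2) inductively to the parameter $2\sigma'$ and the family $(\beta_j^\flat,\Phi_j^\flat)_{j\ne i}$, with this difference as $E_0$ and all other $E_j$ zero. It follows that $\Phi_i^\flat=c_ir_{\sigma'}$.

Since $s_U$ is central for the parameter $U$, we have $\Pi_U=\Pi_U^+$. By Proposition 3.4, $\Phi_i^\flat$ therefore determines $\Phi_i$. This proves (1).

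After rescaling, three indices $1,2,3$ have $\beta_i=U$ and the same element
$$\Phi_i=\Phi=\xi r_{\sigma'}+\text{terms of degree }0.$$
The three relations (4.1) among them give $E_1\star\Phi\in\mathcal V(\psi+2U)$. Put
$$P=E_1+E_0\star\Phi\in\mathcal V(\psi+U),\qquad P'=E_1\star\Phi+r_UE_0\in\mathcal V(\psi+2U).$$
By (2.1), $r_U=r_X^2-r_{U'}$, which has leading term $\xi^2r_{\sigma'}^2$. Hence $\deg P\le m$ and $\deg P'\le m+1$, and the coefficients in these degrees satisfy
$$P'_{m+1}=r_{\sigma'}P_m. \tag{4.2}$$

By Proposition 3.4, $P$ is supported on $\Pi^-_{\psi+U}$ and is determined by $P_m$. Similarly, $P'$ is supported on $\Pi^-_{\psi+2U}$ and is determined by $P'_{m+1}$.

By Lemmas 3.2 and 3.3, both sides of (4.2) lie in $\mathcal V(\psi^\flat+2\sigma'+U')$. The right side is supported where $\langle s_{U'},\cdot\rangle=g(\psi)$. The left side is supported where this sign is $-g(\psi)$. So both vanish, and $P=P'=0$. Applying $p$ gives
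$$E_0(\Phi^2-r_U)=0.$$

If $U'$ is compatible, then $\Phi^2\ne r_U$. Otherwise $(r_X-\Phi)(r_X+\Phi)=r_{U'}$ would be nonzero of degree zero. Both factors would have degree zero, whereas $\deg r_X=1$. Hence $E_0=0$.

If $U'$ is incompatible, no member over $\Pi^-_{\psi+2U}\subset\Pi_{\psi+U+U'}$ is visible. The element $r_UE_0$ has degree at most $m+1$, so it is supported there. Again $E_0=0$.

Now $P=0$ gives $E_1=0$. For any other $j$, we obtain $E_j\in\mathcal V(\psi+\beta_j)$ and $E_j\star\Phi\in\mathcal V(\psi+\beta_j+U)$. Repeat the argument with $(\psi,E_0,E_1)$ replaced by $(\psi+\beta_j,E_j,0)$. This gives $E_j=0$. ∎

## 5. The trace formula on a fibre

Global parameters $A,B,\dots$ will be discrete, that is, sums of distinct orthogonal $\mu\nu_b$ with $\mu$ cuspidal. Elements $s\in\mathcal S_{\tilde A}$ correspond to unordered decompositions $A=A_1+A_2$ with at least one part neutral. Put
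$$\varepsilon(A,B)=\prod_{\mu\nu_b\subset A,\ \mu'\nu_{b'}\subset B}\varepsilon(\tfrac12,\mu\times\mu')^{\min(b,b')}.$$
Root numbers of pairs of the same type equal $1$, and $\varepsilon_A(s)=\varepsilon(A_1,A_2)$ [A, §1.5].

Put $\Lambda=\lambda(\tilde G(\mathbb A))/\mathbb A^{\times2}$ and $\Gamma=\lambda(\tilde G(F))/F^{\times2}$. Then $\Gamma$ is discrete and cocompact in $\Lambda$, and $Y$ is dual to $\Lambda/\Gamma$. Give this quotient volume one.

Let $a\in F^\times$. Compatibility now means compatibility at every place. We evaluate distributions on $G^a(\mathbb A)$ using the unit test function outside a sufficiently large finite set of places. They then become finite sums of tensor products of local characters. Put $\mathcal V(A)=\otimes_v\mathcal V(A_v)$.

**Proposition 5.1.** *For compatible $A$ there are stable distributions $S_A$ on $G^a(\mathbb A)$, with $S_0=1$, such that*
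$$T_A^a:=\frac1{|\mathcal S_{\tilde A}|}\sum_{s\in\mathcal S_{\tilde A}}S_{A_1}\star S_{A_2}=\sum_{\langle\cdot,\tilde\pi\rangle=\varepsilon_A}z(\tilde\pi,a)\,\tilde\pi. \tag{5.1}$$
*The last sum is over representatives of the visible twist classes over $\Pi_A$, and $z(\tilde\pi,a)\in\{0,\pm\omega_{\tilde\pi}(a)^{-1/2}\}$.*

*Suppose $m_A=1$, or the constituents of $\tilde\pi|_G$ are not $\theta$-invariant. Then $z(\tilde\pi,\cdot)$ is a character of the group of those $a$ for which $\tilde\pi$ is visible.*

*Finally, with $T^a_A=0$ for incompatible $a$,*
$$\operatorname{tr}\big(\tilde f\mid L^2_A(\tilde G,\tilde\zeta)\big)=\frac{m_A}{|\alpha(\mathcal S_A)|}\sum_{a\in\Gamma}T_A^a(\tilde f|_{G^a}). \tag{5.2}$$

*Proof.* The group $\tilde G(F)G(\mathbb A)$ acts on $L^2_A(G)$. Let $R^a$ be the trace of this action on $G^a(\mathbb A)$. It is the $A$-part of the discrete trace formula for the twisted space $G^a$. Proper Levi subgroups do not contribute, since their parameters are not multiplicity-free sums of self-dual constituents.

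The space $G^a$ is quasisplit with inner torsion. Its endoscopic data and stabilization constants are those of $G$, and its endoscopic spaces are the $G_1^a\times G_2^a$. Its transfer factors are the restrictions of those for $\tilde G$. Apply [MW], and decompose by Hecke eigenvalues as in [A, §3.3].

Normalize the $A$-part of the stable trace formula as $m_A|\mathcal S_A|^{-1}S_A$. The constants are those of [A, §4.4], and give
$$R^a=m_A|\mathcal S_A|^{-1}\sum_{s\in\mathcal S_A}\operatorname{Tran}(S_{A_1}\otimes S_{A_2}).$$
An odd-dimensional part is twisted by its determinant, as usual. The term indexed by $s$ transforms by $\alpha(s)$ under conjugation by $\tilde G(\mathbb A)$. So the average of $R^a$ over $\Lambda/\Gamma$ is $m_A|\alpha(\mathcal S_A)|^{-1}T_A^a$. The induced character formula now gives (5.2).

Fix a lift $\tilde\pi$. Each visible automorphic class $\pi\subset\tilde\pi|_G$ contributes to $R^a$ its twisted character times a scalar $m_Az$. Here $z$ is an average of $m_A$ ratios between an automorphic extension of $\pi$ and the extension given by $\tilde\pi$. Each ratio has square $\omega_{\tilde\pi}(a)^{-1}$, because $Z(F)$ acts trivially on $L^2_A(G)$.

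If $m_A=1$, this ratio is a character of $a$. The same holds if the two summands are $\pi$ and $\pi^\theta\not\cong\pi$, since they contribute equally.

The stabilization shows that $R^a$ is invariant under the common kernel of $\alpha(\mathcal S_A)$. This kernel permutes the automorphic classes in $\tilde\pi|_G$ transitively, so $z$ is the same for all of them. They form a fraction $|\alpha(\mathcal S_A)|^{-1}$ of the constituents. Averaging gives (5.1). ∎

## 6. Auxiliary parameters

Fix $\psi=\sum\mu_i\nu_{b_i}$, possibly zero, and a finite set $\Gamma_0\subset F^\times$ of elements compatible with it. Fix a finite place $u$ at which $\psi$ is unramified, every $\det\mu_i$ is trivial, and the elements of $\Gamma_0$ are squares of units.

Call a parameter $B$ *auxiliary* if it is compatible with $\Gamma_0$ and the following two conditions hold.

- For each cuspidal $\mu$ occurring in $B$, $\mu_u$ is a nonempty multiplicity-free sum of irreducible two-dimensional representations of $W_{F_u}$ of the type of $\mu$, together with the trivial character if $\dim\mu$ is odd.
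- Different $\mu$ share no two-dimensional constituent at $u$.

Auxiliary parameters are *independent* if they share no such constituent. A *block* is an auxiliary parameter $\mu\nu_b+\mu\nu_{b-2}$. Blocks are neutral.

**Lemma 6.1.** *Fix a type, orthogonal or symplectic, and a quadratic Hecke character $\eta$ with $\eta_u=1$. Take $\eta=1$ for symplectic type. Let $V\not\ni u$ be a finite set containing the archimedean places, outside which $\psi$ and $\eta$ are unramified and $\Gamma_0$ consists of units.*

*For $v\in V$, let $\delta_v$ be a multiplicity-free sum of irreducibles of the given type, with determinant $\eta_v$. Assume that the $\dim\delta_v$ have the same parity.*

*Then there is a cuspidal $\mu$ of this type and determinant $\eta$ such that, for $v\in V$, $\mu_v$ is $\delta_v$ plus a sum of non-self-dual characters. We can take $\mu_u$ of the auxiliary form, avoiding any finite set of two-dimensional constituents. The only other ramified places are two places $u',w$, which satisfy the conditions imposed on $u$.*

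*Proof.* We follow the globalization method of [SV, §16] and [ILM, Appendix A]. Choose a large $N$ of the given parity, divisible by 4 if it is even. Let $H$ be the corresponding quasisplit classical group, twisting parameters by $\eta$ if $N$ is odd.

For $v\in V$, complete $\delta_v$ to a multiplicity-free tempered parameter $\phi_v$ of dimension $N$, using dual pairs of unramified unitary characters in general position. At $u'$ choose an irreducible parameter. Take $\nu_N$ on the Deligne $\mathrm{SL}_2$, except in the even orthogonal case; there take $\rho\otimes\nu_{N/2}$ with $\rho$ two-dimensional and symplectic. At $u$ choose a parameter of the required form with trivial determinant, and a supercuspidal $\pi_u$ in its packet.

Form Poincaré series from a matrix coefficient of $\pi_u$, arbitrary compactly supported functions at $V'=V\cup\{u'\}$, a shrinking congruence subgroup at $w$, and units elsewhere. These series are cuspidal. For sufficiently small level, only the identity of $H(F)$ contributes to their inner products. Thus $L^2(H(F_{V'}))$ is weakly contained in the resulting cuspidal spectrum.

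We obtain cuspidal representations whose $V'$-components converge to a tempered representation with parameters $\phi_v$. Their global parameters $\mu^{(j)}$ are generic, because of the component at $u$.

Infinitesimal characters converge, and the exponents of $\mu^{(j)}_v$ stay in a compact subset of $(-\frac12,\frac12)$ [MS]. So a subsequence of the $\mu_v^{(j)}$ converges to a parameter with exponents in this interval and the infinitesimal character of $\phi_v$.

At a finite or complex place, this limit must be $\phi_v$. At a real place, it agrees with $\phi_v$ apart from the signs of its characters. There are at most two self-dual characters, and the determinant determines them.

The limit is multiplicity free. So self-duality forces the constituents converging to self-dual ones to be eventually constant. For large $j$, the parameter $\mu^{(j)}$ has the stated local form. It is cuspidal because it is irreducible at $u'$. ∎

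A parameter $\mu\nu_b$ obtained in this way is automatically compatible with $\Gamma_0$ outside $V$.

**Lemma 6.2.**

1. *Suppose $\Gamma_0=\{a\}$ and $v\ne u$. For every compatible orthogonal $\delta\nu_b$ at $v$ with $b\ge2$, there are infinitely many independent blocks $\tau$ with $\tau_v^{\rm gp}=U(\delta,b)$.*
2. *There are infinitely many independent sums of blocks $C$, each with an odd-dimensional simple summand, such that $\varepsilon(A,C)=\varepsilon(A,\psi-A)$ for all subsums $A\subset\psi$.*

*Proof.* (1) For symplectic $\delta$, apply Lemma 6.1 with zero at the other places of $V$. For orthogonal $\delta$, use weak approximation to choose a norm from $F[\sqrt a]$ whose quadratic character $\eta$ satisfies $\eta_v=\det\delta$ and $\eta_u=1$. Then $\eta_{v'}(a)=1$ at every place. At the other places of $V$ use $\eta_{v'}$, $1+\eta_{v'}$ or $0$, as the parity and determinant require.

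(2) Fix $j$. Apply Lemma 6.1 with $\eta=\det\mu_j$. Let $\delta_v$ be the sum of the constituents of $\mu_{j,v}$ that have the type of $\mu_j$ and odd multiplicity. Call the result $\mu_j^*$.

For $\mu_i$ of the opposite type, compare the local root numbers of $\mu_j^*\times\mu_i$ and $\mu_j\times\mu_i$. Use the formula $\varepsilon(\frac12,\rho+\rho^\vee)=\det\rho(-1)$. At every place their ratio has the form
$$e_v^{\dim\mu_i}\,\det\mu_{i,v}(-1)^{(\dim\mu_j^*-\dim\mu_j)/2},$$
with a sign $e_v$ independent of $i$. At $v\in V$, this holds because $\mu_j^*$ and $\mu_j$ differ by dual pairs. At $u,u',w$, it holds because $\mu_i$ is a sum of unramified dual pairs and at most one trivial character. Elsewhere everything is unramified.

The global ratio is therefore $e^{\dim\mu_i}$ for one sign $e$. It can be nontrivial only if $\mu_j^*$ is symplectic. If so and $e=-1$, twist $\mu_j^*$ by a quadratic character $\chi$ that is trivial at $V\cup\{u,w\}$ and unramified nontrivial at $u'$.

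This twist changes the sign of the Steinberg root number at $u'$. The newly ramified places contribute a power of $\prod_v\chi_v(-1)=1$. Compatibility is automatic for symplectic $\mu_j^*$. So we may assume that $\mu_j^*$ and $\mu_j$ have the same root numbers against every $\mu_i$.

The pairing of $\mu_i\nu_{b_i}$ with the block $\mu_j^*\nu_{c+1}+\mu_j^*\nu_{c-1}$ is $\varepsilon(\frac12,\mu_i\times\mu_j)$ if $b_i=c$, and $1$ otherwise. Include such a block, with a fresh $\mu_j^*$, for every $j$ and every level $c$ of $\psi$ such that $c\not\equiv b_j\pmod2$ and $\min(c,b_j)$ is odd. Add one block of large level with odd-dimensional $\mu$. The sum is the required $C$. ∎

## 7. The stable distributions

Call a subsum $A\subset\psi$ *admissible* if $A$ or $\psi-A$ is neutral.

**Lemma 7.1.** *Let $A$ be admissible and $B\ne0$ auxiliary, with $B$ neutral if $A\ne0$. Let $\mathcal N\subset\mathcal S_{\widetilde{A+B}}$ be the subgroup of decompositions that keep $B$ together.*

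1. *Every character trivial on $\mathcal N$ equals $\langle\cdot,\tilde\pi\rangle$ for a member that is top at all places except $u$.*
2. *The sum of the terms of (5.1) over any coset of $\mathcal N$ lies in $\mathcal V(A+B)$.*
3. *One has $S_{B_1}\star S_{B_2}=\varepsilon_B(s)S_B[s]$. Up to a nonzero scalar,*
$$S_B=\Theta_{B_u}\otimes\sum\pm\tilde\pi^u,$$
*where all visible twist classes away from $u$ occur, with a fixed central character.*

*Proof.* At $u$, the element $a$ is a square, and the good parity part of the parameter is co-tempered. Its packet is Aubert dual to a tempered packet, and all characters of its component group occur [AG+]. The stable distributions supported on it form a line [X3, Thm. 8.1]. The two-dimensional constituents at $u$ record how $s$ divides $B$. This proves (1).

Induct on the number of simple summands in (5.1). We find that each stable distribution there is supported on the packet at $u$. Its factor at $u$ is therefore the stable packet character. So the term indexed by $s$ has factor $\Theta_{(A+B)_u}[s]$.

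These factors are linearly independent for distinct local images of $s$. A linear operator acting only at $u$ thus extracts the sum over a coset of $\mathcal N$. Since $T^a_{A+B}\in\mathcal V(A+B)$, this proves (2).

For $A=0$, the place $u$ separates all terms. Compare them in the identity $T_B^a[s]=\varepsilon_B(s)T_B^a$. This gives the first assertion of (3). It follows that $T^a_B$ is the part of $S_B$ with character $\varepsilon_B$.

Every $\tilde\pi^u$ can be completed at $u$ to have this character. If $m_B=2$, all constituents of $B_u$ have even dimension, so $\pi_u^\theta\not\cong\pi_u$ [A, Thm. 8.4.1]. Proposition 5.1 now gives the second assertion. ∎

**Proof of Theorem C.** The $p$-adic case is [X3, Thm. 6.4, §9]. The complex case is immediate, since $\tilde G(\mathbb C)=Z(\mathbb C)G(\mathbb C)$.

Over $\mathbb R$, the required identities on $G^1$ are Arthur's. It remains to choose the lifts so that they hold on $G^{-1}$. For incompatible parameters all characters vanish there. By (L3), we may therefore assume that the real parameter $\beta$ is compatible and of good parity. Its constituents are $\delta\nu_b$ with $\delta$ trivial or symplectic.

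Take $F=\mathbb Q$, $a=-1$, $u=5$ and $\psi=0$. Lemma 6.1 gives an auxiliary $B$ with $B_\infty^{\rm gp}=\beta$, using one simple summand for each constituent. Take top coefficients of $S_B$ at the finite places, and divide by $r_\zeta$ at infinity. By Lemma 7.1(3), the result $\Theta^B$ is stable and is a nonzero multiple of $\sum\pm\tilde\pi$, summed over all visible members.

Top coefficients are multiplicative by (L2). Hence $\Theta^{B_1}\star\Theta^{B_2}$ is proportional to $\Theta^{B_1+B_2}[s]$.

The line spanned by $\Theta^B$ depends only on $\beta$. Indeed, given another choice $B'$, take blocks $\tau_j$ independent of both, such that the $\Theta^{\tau_j}$ form a rich test family. Apply Proposition 4.1(2) with $E_0=\Theta^B-c\,\Theta^{B'}$ and all other $E_j$ zero. Here $c$ is chosen to kill the top coefficient.

Twisting by $\mathrm{sgn}\circ\lambda$ changes the sign of a character on $G^{-1}$. So, once the lift of the top member is fixed, there is a unique choice of lifts with its central character for which $\Theta_{\tilde\beta}$ is proportional to $\Theta^B$. This sum is stable, and hence contains the whole top L-packet. The endoscopic identities hold up to scalars, and the top coefficients show that these scalars equal 1. ∎

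From now on, $\Theta_{\tilde A}$ denotes the product of the stable characters of Theorem C, restricted to $G^a$. Its line is independent of the lifts.

**Proposition 7.2.** *If $A$ is admissible and $B$ is a sum of independent blocks, possibly empty, then $S_{A+B}\in\mathbb C\,\Theta_{\widetilde{A+B}}$.*

*Proof.* We may take $\Gamma_0=\{a\}$. Induct on the number of summands of $A$. It suffices to identify the factor at each place $v$, and the place $u$ has been treated.

For $v\ne u$, use Lemma 6.2(1) to choose independent blocks $\tau_j$, three for each $U(\delta,c)$ needed for richness with respect to $(A+B)_v$. Let $B_i$ run through $0$, $B$ and the $\tau_j$. Apply $p$ at all places other than $v$. Let $\Omega$ be the fraction field of the tensor product of the rings $\mathcal R$ at these places.

By Lemma 7.1(3), the $\Phi_i=S_{B_i}$ form a test family over $\Omega$. The local packet characters also form one. Proposition 4.1(1) gives $S_{\tau_j}\in\Omega\,\Theta_{\tilde\tau_{j,v}}$.

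Now apply Proposition 4.1(2) to the parameter $B_v$ and the family of the $\tau_j$. Take $E_0=S_B-c\,\Theta_{\tilde B_v}$, with top coefficient zero, and all other $E_j$ zero. This gives $S_B\in\Omega\,\Theta_{\tilde B_v}$, and settles $A=0$.

Let $A\ne0$. By (5.1) and induction, $S_A\in\mathcal V(A)$. Apply Lemma 7.1(2) to the coset separating $B_i$ from $B_j$. The terms that split $A$ properly lie in $\mathcal V(A+B_i+B_j)$ by induction. Therefore
$$S_{A+B_i}\star S_{B_j}+S_{A+B_j}\star S_{B_i}\in\mathcal V(A+B_i+B_j).$$
The stable characters away from $v$ embed in an $\Omega$-vector space. For any linear form $\ell$ on that space, put
$$E_i=\ell(S_{A+B_i})-c_i\Theta_{\widetilde{(A+B_i)}_v},$$
with $c_i$ chosen to kill the top coefficient. These elements satisfy (4.1), so they vanish. ∎

## 8. Proof of Theorem A

Choose local lifts, almost all unramified, with central character $\tilde\zeta$ for $\psi$. Let $e_A$ be the top term of $\Theta_{\tilde A}$. Let $c_A$ be $\varepsilon_A(s^\circ_A)$ times the top term of $S_A$. Both lie on the same line, and they multiply as in §4. They depend on $a$.

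The sign $\varepsilon_A(s_A^\circ)$ is the product of the pairings $\varepsilon$ over all pairs of summands of $A$. By Proposition 7.2, the coefficient of a visible $\tilde\pi\in\Pi_{\tilde A}$ in $T_A^a$ is therefore
$$\frac1{|\mathcal S_{\tilde A}|}\sum_s\varepsilon_A(s_A^\circ s)\,\langle s_A^\circ s,\tilde\pi\rangle\,\frac{c_{A_1}c_{A_2}}{e_A}. \tag{8.1}$$
This formula applies equally with $A+B$ in place of $A$. Put
$$d_A=|\mathcal S_{\tilde A}|^{-1}\sum_sc_{A_1}c_{A_2}.$$
For members with character $\varepsilon_A$, the coefficient (8.1) equals $d_A/e_A$. Thus
$$T_\psi^a=\kappa(a)\sum_{\tilde\pi\in\Pi_{\tilde\psi},\ \langle\cdot,\tilde\pi\rangle=\varepsilon_\psi}\tilde\pi,\qquad\kappa(a)=d_\psi/e_\psi. \tag{8.2}$$

It remains to show that $\kappa$ is multiplicative. This does not follow directly from Proposition 5.1, since no single member in (8.2) need be visible for all compatible $a$.

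**Lemma 8.1.** *The function $\kappa$ is a quadratic character of the group of $a\in F^\times$ compatible with $\psi$.*

*Proof.* Take $\Gamma_0=\{a',a'',a'a''\}$, and choose $C_1,C_2,\dots$ as in Lemma 6.2(2). Below, $B$ is a finite sum of distinct $C_j$, and $|B|$ is their number. For $A+B$ we use the lift $\tilde A\tilde B$.

By Lemma 7.1(3), $c_{B_1+B_2}=c_{B_1}c_{B_2}\ne0$. Moreover $c_B/e_B$ is one of the characters $z(\tilde\pi,\cdot)$ of Proposition 5.1.

Fix $a\in\Gamma_0$. For admissible $A$ and $B=B_1+B_2\ne0$, put
$$h(B_1,B_2)=\sum_{A=A_1+A_2}\varepsilon(A_1,A_2+B)\,c_{A_1+B_1}c_{A_2+B_2}.$$
The sum is over ordered decompositions with one part neutral. These are the elements of the group $\mathcal N$ of Lemma 7.1.

Apply (8.1) to the members supplied by Lemma 7.1(1), and use Fourier inversion modulo $\mathcal N$. If $\varepsilon_{A+B}$ is nontrivial on $\mathcal N$, all these coefficients vanish, so $h=0$. Otherwise only the character $\varepsilon_{A+B}$ contributes, and $h=|\mathcal N|\,d_{A+B}$.

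In both cases $h$ is independent of the splitting of $B$. By Proposition 5.1, $h/(c_Be_A)$ lies in a finite set independent of $B$.

We claim that, after discarding finitely many $C_j$,
$$c_{A+B}=c_Ac_B. \tag{8.3}$$
Induct on $A$, the case $A=0$ being trivial. Put $y(B)=c_{A+B}/c_B-c_A$ and $\iota=\varepsilon(A,\psi-A)$. By induction,
$$h(B_1,B_2)/c_B=h_0+y(B_2)+\iota^{|B|}y(B_1),$$
where $h_0$ depends only on $A$ and the parity of $|B|$. Independence of the splitting gives
$$y(B)=y(B_2)+\iota^{|B|}y(B_1).$$

Suppose $\iota=-1$. Taking $B_1=B$ gives $y(B)=0$ for odd $|B|$. Splitting an even sum into two odd sums gives $y=0$ in general.

Suppose $\iota=1$. Then $y$ is additive and takes finitely many values. If infinitely many $y(C_j)$ were nonzero, infinitely many would be equal, and their sums would take infinitely many values. So only finitely many are nonzero. This proves (8.3).

Choose one $C=C_j$ for which (8.3) holds for all admissible $A$ and all $a\in\Gamma_0$. By the choice of root numbers, $\varepsilon_{\psi+C}$ is trivial on $\mathcal N$. Evaluating $h(0,C)$ gives
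$$d_{\psi+C}=d_\psi c_C.$$
Lemma 7.1(1) gives a member with character $\varepsilon_{\psi+C}$ that is top away from $u$. It is visible for every element of $\Gamma_0$. Also $m_{\psi+C}=1$, because $C$ has an odd-dimensional summand.

By Proposition 5.1, $d_{\psi+C}/e_{\psi+C}$ is therefore the restriction of a character to $\Gamma_0$. So is $c_C/e_C$. Their quotient is $\kappa$, whence $\kappa(a'a'')=\kappa(a')\kappa(a'')$. The same proposition gives $\kappa(a)^2=\tilde\zeta(a)^{-1}=1$. ∎

Let $\Lambda_\psi\subset\Lambda$ be the open subgroup of elements compatible with $\psi$ at every place. Extend $\kappa$ from the discrete subgroup $\Gamma\cap\Lambda_\psi$ to a character of $\Lambda$, and twist $\Pi_{\tilde\psi}$ by it. This preserves the central character and arranges that $\kappa=1$.

Let $\mathcal W$ be the direct sum of the members of $\Pi_{\tilde\psi}$ with character $\varepsilon_\psi$. By (8.2), $T^a_\psi$ is the restriction of the character of $\mathcal W$ to $G^a$. This holds for every $a\in\Gamma$, since both sides vanish for incompatible $a$. Poisson summation for $\Gamma\subset\Lambda$ turns (5.2) into
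$$\operatorname{tr}\big(\tilde f\mid L^2_\psi(\tilde G,\tilde\zeta)\big)=\frac{m_\psi}{|\alpha(\mathcal S_\psi)|}\sum_{\omega\in Y}\operatorname{tr}(\mathcal W\otimes\omega)(\tilde f).$$
By (S2), twisting by $\alpha(\mathcal S_\psi)$ fixes $\mathcal W$. Linear independence of characters gives the decomposition in Theorem A.

Finally, two packets normalized by $\kappa=1$ differ by a character trivial on $\Gamma\cap\Lambda_\psi$. Such a character lies in $Y\cdot\Lambda_\psi^\perp$, and $\Lambda_\psi^\perp$ fixes the packet by (S2). So the normalized packet is unique up to $Y$. ∎
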